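\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jD}{\langle D\rangle}
\newcommand{\dv}{\operatorname{div}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{Def}{Definition}

\begin{document}
\title{Scattering of large solutions to coupled wave and Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

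\begin{abstract}
We solve the large data scattering problem for a class of defocusing cubic systems in
$\R^{1+3}$ containing both massless and massive fields. The class includes Segal's system
with potential $u^2v^2$ when one of the two masses vanishes. Every finite energy solution
approaches a free solution in $H^s$, $s<1$. If the massless data also lie in
$\dot H^{1/2}\times\dot H^{-1/2}$, we obtain asymptotic completeness in a norm that includes
the energy. Solutions with smooth compactly supported data decay at the linear rates $t^{-1}$
and $t^{-3/2}$. Neither field is assumed to be small or symmetric. As an application, we get
the same decay for an axisymmetric class of solutions to the massive Maxwell-Klein-Gordon
equations in which both fields are arbitrarily large.
\end{abstract}

\section{Introduction}
The subject of this paper is the long time dynamics of the Cauchy problem
\begin{equation}\label{EQ}
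\begin{cases}
\pa_t^2u-\Delta u=-\pa_uW(u,v),\\
\pa_t^2v-\Delta v+M^2v=-\pa_vW(u,v),\\
\phi(0,x)=\phi_0(x),\quad \pa_t\phi(0,x)=\phi_1(x)
\end{cases}
\end{equation}
on $\R^{1+3}$ with data of arbitrary size. Here $\phi=(u,v)$ takes values in
$\R^k\times\R^l$, $M$ is a diagonal matrix with positive entries and $W$ is a nonnegative
quartic potential. The main example is
\begin{equation}\label{SEGAL}
\pa_t^2u-\Delta u+v^2u=0,\qquad \pa_t^2v-\Delta v+v+u^2v=0.
\end{equation}
This is Segal's model \cite{segal} of two interacting scalar fields, with one mass equal to
zero.

\bigskip

For the single equation $\pa_t^2\phi-\Delta\phi+m^2\phi+\phi^3=0$, I.~Segal conjectured that
the scattering operator exists for large data, see \cite{MS71}. This was proved by W.~Strauss
\cite{strauss} for $m=0$ and by C.~Morawetz and W.~Strauss \cite{MS72} for $m>0$. The first
proof uses the conformal conservation law, which a mass destroys. The second uses the $L^2$
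bound and the integrable decay rate $t^{-3/2}$, both of which require a mass. Neither proof
applies to \eqref{SEGAL}, and to our knowledge the large data problem for \eqref{SEGAL} has
remained open.

The closest results on systems with both types of fields allow one of the two fields to be
large. A.~Fang, Q.~Wang and S.~Yang \cite{FWY} treated the massive Maxwell-Klein-Gordon
equations with a large Maxwell field and a small scalar field. Y.~Cai, S.~Dong, K.~Li and
J.~Zhao \cite{CDLZ} treated the Klein-Gordon-Zakharov system with a large massless field and
the Dirac-Klein-Gordon system with a large massive field. These systems have quadratic
couplings, which are stronger than ours. For \eqref{EQ} we allow both fields to be large.

\bigskip

We write $\phi[t]=(\phi(t),\pa_t\phi(t))$. The energy space $\cH$ consists of the data with
\[
u[0]\in\dot H^1\times L^2,\qquad v[0]\in H^1\times L^2.
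\]
The space $\cX$ consists of the data in $\cH$ with
$u[0]\in\dot H^{1/2}\times\dot H^{-1/2}$, and carries the sum of the two norms. A
\emph{free solution} is a solution of \eqref{EQ} with $W=0$.

\begin{Def}\label{adm}
A homogeneous polynomial $W(u,v)$ of degree four is \textbf{admissible} if
\begin{itemize}
\item[(i)] $W(u,v)\geq 0$,
\item[(ii)] $W(-u,v)=W(u,v)$,
\item[(iii)] $W(u,0)=0$.
\end{itemize}
\end{Def}

Examples are $g|u|^2|v|^2+\lambda|v|^4$ with $g,\lambda\geq0$, and $|u\times v|^2$ when
$k=l=3$. No coercivity is required. For admissible $W$, problem \eqref{EQ} is globally well
posed in $\cH$, see Section 2. Our results are the following. The limits are stated as
$t\to+\infty$, and the same statements hold as $t\to-\infty$.

\begin{thm}\label{thm1}
Let $W$ be admissible and let $\phi=(u,v)$ solve \eqref{EQ} with any data in $\cH$. Then
$\phi$ has the following properties.
\begin{itemize}
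\item[(1)] Dispersion: $\|v(t)\|_{L^q}\to0$ for all $2<q<6$.
\item[(2)] Spacetime bounds:
\[
\int_{\R^{1+3}}|u|^2|v|^2\,dxdt+\int_\R\|v(t)\|_{L^{10/3}}^5\,dt<\infty .
\]
\item[(3)] Scattering: there is a free solution $\phi_+$ with data in $\cH$ such that
\[
\|\phi[t]-\phi_+[t]\|_{H^s\times H^{s-1}}\to0,\qquad\forall s<1.
\]
\end{itemize}
\end{thm}

\begin{thm}\label{thm2}
Let $W$ be admissible and $\phi[0]\in\cX$. Then $\phi\in L^4(\R^{1+3})$, $\phi_+[0]\in\cX$
and
\[
\|\phi[t]-\phi_+[t]\|_{\cX}\to0 .
\]
The map $\phi[0]\mapsto\phi_+[0]$ is a bijection of $\cX$. In particular, the scattering
operator is defined on all of $\cX$.
\end{thm}

\begin{thm}\label{thm3}
Let $W$ be admissible and $\phi_0,\phi_1\in C_0^\infty(\R^3)$. Then for every spacetime
multi-index $\alpha$
\[
|\pa^\alpha u(t,x)|\leq C_\alpha(1+|t|)^{-1},\qquad
|\pa^\alpha v(t,x)|\leq C_\alpha(1+|t|)^{-\frac32},
\]
where $C_\alpha$ depends on $\alpha$, $M$, $W$ and the data.
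\end{thm}

\begin{remark}
Both rates are optimal, since \eqref{SEGAL} reduces to a free equation when $u=0$ or $v=0$.
\end{remark}

\begin{remark}
Condition (iii) excludes the self-interaction $|u|^4$ of the massless field. It makes the
equation for $u$ linear once $v$ is given, and our proof depends on this. We also do not
prove convergence in the energy norm for data in $\cH\setminus\cX$.
\end{remark}

The theorems apply to a class of solutions of the massive Maxwell-Klein-Gordon equations
\begin{equation}\label{MKG}
\pa^\nu F_{\mu\nu}=\operatorname{Im}(\psi\,\overline{D_\mu\psi}),\qquad D^\mu D_\mu\psi=\psi,
\qquad F=dA,\quad D_\mu=\pa_\mu+iA_\mu,
\end{equation}
with metric $\operatorname{diag}(-1,1,1,1)$. Let $(\varrho,\theta,x_3)$ be cylindrical
coordinates and $e_\theta$ the unit angular vector. We call a vector field \emph{azimuthal} if
it has the form $a(\varrho,x_3)e_\theta$.

\begin{cor}\label{corMKG}
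Let $\vec A[0]$ be azimuthal and let $\psi[0]$ be real and axisymmetric, all smooth, compactly
supported and of arbitrary size. Then \eqref{MKG} has a global smooth solution with these data
and $A_0=0$. It scatters in $\cX$ to a free solution and obeys
\[
|F|\leq C(1+|t|)^{-1},\qquad |\psi|+|D\psi|\leq C(1+|t|)^{-\frac32}.
\]
\end{cor}

These solutions have zero charge density. We make no claim about general large solutions of
\eqref{MKG}.

\bigskip

Scattering in the energy space for a single massive equation is due to P.~Brenner
\cite{brenner}, J.~Ginibre and G.~Velo \cite{GV} and, in low dimensions, K.~Nakanishi
\cite{nakanishi}. For Segal's system with masses, J.~Ferreira and G.~Perla Menzala \cite{FM}
proved $t^{-3/2}$ decay of small solutions and local energy decay of finite energy solutions.
Small solutions of wave-Klein-Gordon systems have been studied extensively, see for instance
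\cite{georgiev}, \cite{katayama}, \cite{LM}, \cite{IP}. Conditional large data results for the
Dirac-Klein-Gordon system are in \cite{CH}.

\bigskip

Each field in \eqref{SEGAL} acts on the other as a large time dependent potential. Positivity
of the potential $v^2$ does not control $u$: a nonnegative, compactly supported, time periodic
potential can make waves grow exponentially \cite{CPR}. In the other direction, the energy
bounds $u$ only in $\dot H^1$, which is too weak to make $u^2$ a short range potential for $v$.

We overcome this in three steps. First, the mass term bounds $v$ in $L^2$ on every null plane
and every light cone. It follows that $v^2$ is a potential of Kato type for the wave equation,
and a small one when $v$ is small in $L^{10/3}$. The use of the cone flux in Kirchhoff's
formula goes back to \cite{jorgens}, \cite{MS72}, and our Kato norm is a spacetime analogue of
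the one in \cite{RS}. Second, a variant of the Morawetz inequality \cite{morawetz},
\cite{nakanishi} gives a sequence of times at which the solution is almost outgoing. A weighted
estimate in the Lax-Phillips representation \cite{LP} shows that the free wave launched from
such a time has almost no interaction with $v$. Third, we close a bootstrap argument from that
time on, one derivative below the energy. The conserved energy compensates for the loss at high
frequencies.

\bigskip

Section 2 contains the flux estimates and the linear estimates. In Section 3 we prove the
weighted inequalities and select the outgoing times. Section 4 derives the decay of the
solution from three spacetime assumptions, and Section 5 verifies these assumptions. The
theorems are concluded in Section 6.

\section{Notations and Preliminaries}
We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$. For a time interval $I$, the spaces
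$L^q[I]$ and $L^pL^q[I]$ are $L^q(I\times\R^3)$ and $L^p(I;L^q(\R^3))$. For a free wave or a
free Klein-Gordon solution, $\|\cdot\|_\cE$ is the square root of its conserved energy. Free
solutions may be complex valued.

By Definition \ref{adm}, $W=W_1(u,v)+W_2(v)$, where $W_1$ is quadratic in each of $u$ and $v$.
Both parts are nonnegative, since $W_2=W(0,v)$ and
$W_1=\lim_{\lambda\to\infty}\lambda^{-2}W(\lambda u,v)$. Put $\cN_0=\pa_uW_1$,
$\cN_1=\pa_vW_1$ and $\cN_2=\pa_vW_2$. Then
\begin{equation}\label{struct}
|\cN_0|\les|v|^2|u|,\qquad|\cN_1|\les|u|^2|v|,\qquad|\cN_2|\les|v|^3,\qquad
|\nabla W|\les W^{\frac12}|\phi|.
\end{equation}
For the last bound we may assume $|\phi|=1$, and then it follows from
$0\leq W(\phi+h)\leq W(\phi)+\nabla W(\phi)\cdot h+C|h|^2$, $|h|\leq1$.

Define
\[
e=\tfrac12\left(|\pa_t\phi|^2+|\nabla\phi|^2+|Mv|^2\right)+W,\qquad
p_i=-\pa_t\phi\cdot\pa_i\phi,\qquad \ell=|\pa_t\phi|^2-e.
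\]
Solutions of \eqref{EQ} satisfy
\begin{equation}\label{cons}
\pa_te+\dv p=0,\qquad \pa_tp_i+\pa_j\left(\pa_i\phi\cdot\pa_j\phi+\delta_{ij}\ell\right)=0.
\end{equation}
The energy $E=\int e\,dx$ is conserved and controls the $\cH$ norm. Since $\nabla W$ is locally
Lipschitz from $\dot H^1$ to $L^2$, the classical argument of \cite{jorgens} gives a unique
solution $\phi[t]\in C(\R;\cH)$, depending continuously on the data. Data in $C_0^\infty$ give
smooth solutions with compact support at each time. We derive identities for such solutions and
pass to the limit. Unless stated otherwise, the constants implicit in $\les$ depend only on
$M$, $W$ and $E$.

For a function $f$ on $\R^{1+3}$ and an interval $I$ we set
\begin{align*}
\cF(f)^2&=\esssup_{\si\in\R,\ \om\in S^2}\int_{\R^3}|f(x\cdot\om-\si,x)|^2dx,\\
\cK_I(f)^2&=\esssup_{(t,x),\ \pm}\int_{\R^3}|(1_If)(t\pm|y|,x+y)|^2\frac{dy}{|y|}.
\end{align*}

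\begin{lem}\label{lflux}
For every finite energy solution and every interval $I$,
\[
\cF(v)\les1,\qquad \cK_I(v)\les\|v\|_{L^\infty L^{10/3}[I]}^{5/16}\les1.
\]
For every free Klein-Gordon solution $z$, we have $\cF(z)+\cK_\R(z)\les\|z\|_\cE$.
\end{lem}
\begin{proof}
Let $h$ be bounded with $|\nabla h|\leq1$. For data in $C_0^\infty$, the first identity in
\eqref{cons} gives
\[
E=\int(e-p\cdot\nabla h)(h(x),x)\,dx\geq\frac12\int|Mv(h(x),x)|^2dx.
\]
By truncation the inequality holds for unbounded $h$. This bounds the $L^2(dx)$ norm of $v$ on
all null planes and light cones. By Fatou's lemma, the bound holds on almost every plane and
cone for general data. In particular $\cF(v)\les1$, and the region $|y|>R$ contributes
$O(R^{-1})$ to $\cK_I(v)^2$.

For $f\in H^1(\R^3)$, the inequalities of Hardy and H\"older give
\[
\int_{|y|=r}|f|^2=\int_{|y|<r}\dv\Big(|f|^2\frac yr\Big)dy
\les\|f\|_{L^2(|y|<r)}\|\nabla f\|_2\les r^{\frac35}\|f\|_{10/3}\|\nabla f\|_2 .
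\]
With $\eta=\|v\|_{L^\infty L^{10/3}[I]}$, the region $|y|<R$ therefore contributes
$O(R^{3/5}\eta)$. Take $R=\eta^{-5/8}$. The statement on $z$ is the case $W=0$, together with
homogeneity.
\end{proof}

Let $\dot P_N$, $N\in2^{\mathbb Z}$, be the homogeneous Littlewood-Paley projections. Let
$P_N$, $N=1,2,4,\dots$, be the inhomogeneous ones, so that $P_1$ contains all low frequencies.
The forward solution operator of the wave equation is
\[
Gf(t,x)=\frac1{4\pi}\int_{\R^3}f(t-|y|,x+y)\frac{dy}{|y|}.
\]

\begin{lem}\label{lbil}
For functions $f$, $g$, $h$ on $\R^{1+3}$, free waves $w$ and $\psi\in L^2(\R^3)$,
\begin{align}
\|f\,G(1_Igh)\|_{L^2[I]}&\les\cK_I(f)\,\cK_I(g)\,\|h\|_{L^2[I]},\label{kato}\\
\|fw\|_{L^2[\R]}&\les\cF(f)\,\|w\|_\cE,\label{plane}\\
\|f\dot P_Ne^{\pm it|D|}\psi\|_{L^2[\R]}&\les N^{\frac12}\,\cK_\R(f)\,\|\psi\|_2.\label{half}
\end{align}
\end{lem}
\begin{proof}
Since $G$ has a positive kernel,
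\[
|G(1_Igh)|^2\leq G(1_I|g|^2)\,G(1_I|h|^2)\les\cK_I(g)^2\,G(1_I|h|^2).
\]
Multiply by $1_I|f|^2$, integrate, and use $G^*(1_I|f|^2)\les\cK_I(f)^2$. This gives
\eqref{kato}.

For \eqref{plane}, we may assume that $w$ has data in $C_0^\infty$. Write
$w=\sum_\pm\int e^{i(x\cdot\xi\mp t|\xi|)}a_\pm(\xi)\,d\xi$. The substitution
$\xi=\lambda\om$, $\pm\lambda>0$, yields the Lax-Phillips representation
\begin{equation}\label{LPrep}
w(t,x)=\int_{S^2}H(x\cdot\om-t,\om)\,d\om,\qquad
H(\si,\om)=\int_\R e^{i\lambda\si}\lambda^2a_{\operatorname{sgn}\lambda}(\lambda\om)\,d\lambda.
\end{equation}
By Plancherel's theorem, $\|H\|_{L^2(\R\times S^2)}^2=2\pi\sum_\pm\||\xi|a_\pm\|_2^2
\approx\|w\|_\cE^2$. For any $J\geq0$, the change of variable $\si=x\cdot\om-t$ shows that
\begin{equation}\label{fubini}
\int_{\R^{1+3}}|f|^2\int_{S^2}J(x\cdot\om-t,\om)\,d\om\,dxdt\leq\cF(f)^2\|J\|_{L^1(\R\times S^2)}.
\end{equation}
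Apply the Cauchy-Schwarz inequality in $\om$ to \eqref{LPrep} and take $J=|H|^2$.

Finally, let $\vartheta(|\xi|/N)$ be the symbol of $\dot P_N$. The kernel of
$\dot P_N^2e^{\pm it|D|}$ is
\[
k(t,y)=\frac{1}{2\pi^2|y|}\int_0^\infty\vartheta(\lambda/N)^2e^{\pm it\lambda}
\sin(\lambda|y|)\,\lambda\,d\lambda,
\qquad |k|\les\frac{N^2}{|y|}\sum_\pm\big(1+N\big|t\pm|y|\big|\big)^{-2}.
\]
Hence $|k|*|f|^2\les N\cK_\R(f)^2$. The proof of \eqref{kato} then shows that
$h\mapsto f\,(k*(\bar fh))$ has norm $O(N\cK_\R(f)^2)$ on $L^2[\R]$. Estimate \eqref{half}
follows by the $TT^*$ argument.
\end{proof}

We next recall the linear estimates that we need. Let $\La=\sqrt{M^2-\Delta}$, acting
componentwise. The dispersive estimate for the Klein-Gordon equation (see \cite{brenner},
\cite{GV}) is
\[
\|P_Ne^{it\La}\|_{L^1\to L^\infty}\les N^3(1+N|t|)^{-1}(1+|t|/N)^{-\frac12}.
\]
Interpolation with the $L^2$ bound raises the right side to the power $\frac45$ and gives a
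bound from $L^{10/9}$ to $L^{10}$. Integrating this bound in $t$, we get
\begin{equation}\label{disp}
\int_\R\|P_N\La^{-1}e^{it\La}\|_{L^{10/9}\to L^{10}}\,dt\les N^{\frac45}.
\end{equation}
The same bound, the $TT^*$ argument and the Hardy-Littlewood-Sobolev inequality give the
Strichartz estimate below. The wave case follows in the same way from the decay rate
$N^3(1+N|t|)^{-1}$:
\begin{equation}\label{str10}
\|P_Ne^{\pm it\La}\psi\|_{L^{5/2}L^{10}[\R]}\les N^{\frac45}\|\psi\|_2,\qquad
\|\dot P_Ne^{\pm it|D|}\psi\|_{L^{5/2}L^{10}[\R]}\les N^{\frac45}\|\psi\|_2.
\end{equation}

The Christ-Kiselev lemma \cite{CK} states that if an integral operator in time is bounded from
$L^p_t$ to $L^q_t$ with $p<q$, for Banach space valued functions, then so is its restriction to
$s<t$. Combined with the estimates of Strichartz \cite{strichartz}, it gives, for $T\in I$,
\begin{equation}\label{str4}
\begin{split}
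\|w\|_{L^4[I]}+\sup_I\|w[t]\|_{\dot H^{\frac12}\times\dot H^{-\frac12}}
&\les\|w[T]\|_{\dot H^{\frac12}\times\dot H^{-\frac12}}+\|(\pa_t^2-\Delta)w\|_{L^{4/3}[I]},\\
\|z\|_{L^4\cap L^{10/3}[I]}+\sup_I\|z[t]\|_{H^{\frac12}\times H^{-\frac12}}
&\les\|z[T]\|_{H^{\frac12}\times H^{-\frac12}}+\|(\pa_t^2+\La^2)z\|_{L^{4/3}[I]}.
\end{split}
\end{equation}

\bigskip

From now on we fix a finite energy solution $\phi$. Let $(u^T,v^T)$ be the free solution with
data $\phi[T]$ at time $T$. For $t\geq T$,
\begin{equation}\label{duhamel}
u=u^T-G(1_{[T,\infty)}\cN_0),\qquad v=v^T+v^{(1)}+v^{(2)},\qquad
v^{(j)}=-\int_T^t\frac{\sin((t-s)\La)}{\La}\cN_j\,ds.
\end{equation}
We measure the solution by
\[
\eta(t)=\|v(t)\|_{10/3},\qquad \beta(I)=\big\||u||v|\big\|_{L^2[I]},\qquad
\gamma(I)=\sup_{\|z\|_\cE\leq1}\big\||u||z|\big\|_{L^2[I]},
\]
where $z$ runs over the free Klein-Gordon solutions. The function $\eta$ is continuous. The
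quantities $\beta(I)$ and $\gamma(I)$ are finite for bounded $I$, since $u\in L^\infty L^6$ and
$v,z\in L^\infty L^3$. By \eqref{struct},
\begin{equation}\label{factor}
\cN_0=|v|g_0,\qquad\cN_1=|u|g_1,\qquad\|g_0\|_{L^2[I]}+\|g_1\|_{L^2[I]}\les\beta(I).
\end{equation}
The duals of \eqref{plane}, of \eqref{half} and of the definition of $\gamma$, together with
Lemma \ref{lflux}, read
\begin{align}
\Big\|\int_Ie^{\pm is|D|}|D|^{-1}(|v|g)\,ds\Big\|_2&\les\|g\|_{L^2[I]},\label{dual0}\\
\Big\|\int_Ie^{\pm is|D|}|D|^{-1}\dot P_N(|v|g)\,ds\Big\|_2&\les N^{-\frac12}\|g\|_{L^2[I]},
\label{dualN}\\
\Big\|\int_Ie^{\pm is\La}\La^{-1}(|u|g)\,ds\Big\|_2&\les\gamma(I)\|g\|_{L^2[I]}.\label{dual1}
\end{align}
Lastly, $\|P_Nv\|_2\les N^{-1}$. By the inequalities of H\"older and Bernstein,
\begin{equation}\label{interp}
\|P_Nv(t)\|_{10/3}\les N^{-\frac12}\|P_Nv(t)\|_{10}^{\frac12},\qquad
\|P_Nv(t)\|_{10/3}\les N^{-\frac25}.
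\end{equation}

\section{Weighted Energy Inequalities}
The following proposition supplies the small parameter for the rest of the paper.

\begin{prop}\label{mainprop}
There is a sequence $T_n\to\infty$ such that
\begin{equation}\label{small}
\sup_{t\geq T_n}\|v^{T_n}(t)\|_{10/3}+\big\||u^{T_n}||v|\big\|_{L^2[[T_n,\infty)]}\to0 .
\end{equation}
\end{prop}

The second term contains the nonlinear solution $v$. We will use only its flux bound
$\cF(v)\les1$. We begin with two rough estimates.

\begin{lem}\label{lrough}
As $t\to\infty$, for each fixed $R$,
\[
\int_{|x|>\frac54t}e(t,x)\,dx\to0,\qquad\|\phi(t)\|_{L^2(|x|\leq Rt)}=o(t).
\]
\end{lem}
\begin{proof}
By the energy inequality, the first integral is at most $\int_{|x|>t/4}e(0,x)\,dx$. Since $v$
is bounded in $L^2$, the second claim concerns only $u$. Write $u=u^0+d$, where $u^0$ is the
free wave with data $u[0]$. We have
$\|\cN_0\|_1\les\|v\|_{12/5}^2\|u\|_6\les1$, so that $|\hat d(t,\xi)|\les t^2$. Also
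$\|\nabla d\|_2\les1$. Splitting at $|\xi|=t^{-4/5}$ gives $\|d(t)\|_2\les t^{4/5}$.

By dominated convergence in Fourier space, $\|u^0(t)-u(0)\|_2=o(t)$. By Hardy's inequality and
dominated convergence, $\|u(0)\|_{L^2(|x|\leq Rt)}=o(t)$.
\end{proof}

\subsection{An Averaged Morawetz Inequality}
Put $y=x/t$ and $Y=\nabla+y\pa_t$, so that $tY=L=t\nabla+x\pa_t$ is the vector of Lorentz
boosts. Fix $\chi\in C_0^\infty(\{|y|<\frac32\})$ with $0\leq\chi\leq1$ and $\chi=1$ for
$|y|\leq\frac54$. Define the bounded function
\[
\Theta(t)=\int_{\R^3}\chi(y)\left(|Y\phi|^2+W+(1-|y|^2)^2|\pa_tu|^2\right)dx,\qquad t\geq1.
\]

\begin{lem}\label{lmor}
There is a sequence $T_n\to\infty$ with $\Theta(T_n)+\int_{T_n}^{T_n+1}\Theta\,dt\to0$.
\end{lem}
\begin{proof}
In this proof $f\sim0$ means that $(\log T)^{-1}\int_1^Tf(t)\,t^{-1}dt\to0$ as $T\to\infty$.

Take $\Psi\in C_0^\infty(\R^3)$ equal to $\frac12|y|^2$ for $|y|\leq\frac32$, and let
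$\Phi=t\Psi(x/t)$. Then $\pa\Phi$ is bounded and
\[
\pa_i\pa_j\Phi=t^{-1}\Psi_{ij},\qquad\pa_t\pa_i\Phi=-t^{-1}\Psi_{ij}y_j,\qquad
\pa_t^2\Phi=t^{-1}\Psi_{ij}y_iy_j .
\]
From \eqref{cons} and $e=|\pa_t\phi|^2-\ell$ we obtain
\[
\frac d{dt}\int(\pa_t\Phi\,e+\nabla\Phi\cdot p)\,dx
=\frac1t\int\left(\Psi_{ij}\,Y_i\phi\cdot Y_j\phi+q\,\ell\right)dx,\qquad
q=\Delta\Psi-\Psi_{ij}y_iy_j.
\]
The integral on the left is bounded. Hence
$\int(\Psi_{ij}Y_i\phi\cdot Y_j\phi+q\ell)\,dx\sim0$.

Next we use Euler's identities $\phi\cdot\nabla W=4W$ and $u\cdot\pa_uW=2W_1$. They give
\begin{align*}
\pa_t(\phi\cdot\pa_t\phi)-\pa_j(\phi\cdot\pa_j\phi)&=2(\ell-W),\\
\pa_t(u\cdot\pa_tu)-\pa_j(u\cdot\pa_ju)&=|\pa_tu|^2-|\nabla u|^2-2W_1.
\end{align*}
Multiply by $t^{-1}\zeta(y)$, with $\zeta\in C_0^\infty(\R^3)$, and integrate. By Lemma
\ref{lrough}, the boundary terms are bounded and the terms with derivatives of
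$t^{-1}\zeta(y)$ are $o(t^{-1})$. Thus
\begin{equation}\label{virial}
\int\zeta\,(\ell-W)\,dx\sim0,\qquad\int\zeta\left(|\pa_tu|^2-|\nabla u|^2-2W_1\right)dx\sim0.
\end{equation}

The first relation with $\zeta=q$ allows us to replace $q\ell$ by $qW$ above. The region
$|y|>\frac32$ contributes $o(1)$ by Lemma \ref{lrough}. For $|y|\leq\frac32$ we have
$\Psi_{ij}=\delta_{ij}$ and $q=3-|y|^2\geq\frac34$. We conclude that
\[
\int_{|y|\leq\frac32}\left(|Y\phi|^2+W\right)dx\sim0.
\]
Now take $\zeta=\chi\cdot(1-|y|^2)$ in the second relation of \eqref{virial}. On the support of
$\chi$ we have $0\leq W_1\leq W$ and
$|\nabla u|^2=|y|^2|\pa_tu|^2+O(|Yu||\pa u|)$. By the Cauchy-Schwarz inequality,
$\int\chi\,(1-|y|^2)^2|\pa_tu|^2dx\sim0$. Therefore $\Theta\sim0$. By Fubini's theorem
$\int_t^{t+1}\Theta\sim0$ as well, and the lemma follows.
\end{proof}

\subsection{Outgoing Free Solutions}
The next lemma improves \eqref{plane} when the conformal energy of the wave is small compared
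with $T^2$.

\begin{lem}\label{lwave}
Let $w$ be a free wave with $w[T]\in H^1\times L^2$ compactly supported, $T>0$. Put
\[
Q^2=\|(Sw+2w)(T)\|_2^2+\|Lw(T)\|_2^2,\qquad S=t\pa_t+x\cdot\nabla.
\]
Then for every $\ep>0$
\[
\|fw\|_{L^2[[T,\infty)]}^2\les\cF(f)^2\left(\ep\|w\|_\cE^2+\ep^{-1}T^{-2}Q^2\right).
\]
\end{lem}
\begin{proof}
By approximation we may assume that the data are smooth. We use \eqref{LPrep}. The function
$\lambda^2a_{\operatorname{sgn}\lambda}(\lambda\om)$ is Lipschitz in $\lambda$ and vanishes at
$\lambda=0$. By Plancherel's theorem,
\[
\|\si H\|_{L^2}^2=2\pi\sum_\pm\|(\xi\cdot\nabla_\xi+2)a_\pm\|_2^2
=2\pi\sum_\pm\|(\xi\cdot\nabla_\xi+1)a_\pm\|_2^2.
\]
The second equality holds because $\xi\cdot\nabla_\xi+\frac32$ is skew-symmetric. Now
$-(\xi\cdot\nabla_\xi+1)a_\pm$ are the Fourier coefficients of the free wave $Sw+2w$. Since
$\pa_t(Sw+2w)=\dv Lw$, we get
\[
\|\si H\|_{L^2}\les\|(Sw+2w)[T]\|_{L^2\times\dot H^{-1}}\les Q.
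\]

For $b>0$, $t>0$ and all $x$,
\[
\int_{S^2}\frac{d\om}{1+b^{-2}(x\cdot\om-t)^2}\les\frac bt.
\]
Indeed, the integral is $O(b/|x|)$, which suffices when $|x|\geq t/2$. When $|x|\leq t/2$, the
integrand is at most $b/t$. Take $b=\ep T$. For $t\geq T$, the Cauchy-Schwarz inequality gives
\[
|w(t,x)|^2\les\ep\int_{S^2}J(x\cdot\om-t,\om)\,d\om,\qquad J=(1+b^{-2}\si^2)|H|^2.
\]
The lemma follows from \eqref{fubini}.
\end{proof}

\begin{lem}\label{lKG}
Let $T_n\to\infty$, and let $z_n$ be free Klein-Gordon solutions with compactly supported data
and bounded energy. Assume that
\[
\|Lz_n(T_n)\|_{H^{-2}}+\|\pa_tLz_n(T_n)\|_{H^{-2}}=o(T_n).
\]
Then $\sup_{t\geq T_n}\|z_n(t)\|_{10/3}\to0$.
\end{lem}
\begin{proof}
Consider one component, with mass $m$, and let $\lambda=(m^2+|\xi|^2)^{1/2}$. Write
\[
z_n=\sum_\pm\int e^{i(x\cdot\xi\pm t\lambda)}a_\pm(\xi)\,d\xi,\qquad\|a_\pm\|_2\les1.
\]
The Fourier coefficients of $Lz_n$ are $\mp\nabla_\xi(\lambda a_\pm)$. For fixed $N$, the
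assumption therefore gives $\|\nabla_\xi a_\pm\|_{L^2(|\xi|\leq2N)}=o(T_n)$.

The gradient of the phase is $t\rho(\xi)$, where $\rho=x/t\pm\xi/\lambda$. The map
$\xi\mapsto\xi/\lambda$ is bi-Lipschitz on bounded sets. Hence
$\{|\xi|\leq2N,\ |\rho|\leq2\ep\}$ has measure at most $C_N\ep^3$, uniformly in $(t,x)$. Split
the integral for $P_{\leq N}z_n$ with a smooth cutoff in $\rho/\ep$. On the part where
$|\rho|\geq\ep$, integrate by parts once with the operator
$(it)^{-1}|\rho|^{-2}\rho\cdot\nabla_\xi$. For $t\geq T_n$ and $0<\ep<1$ this gives
\[
\|P_{\leq N}z_n(t)\|_\infty\leq C_N\Big(\ep^{\frac32}+\frac1{\ep^2T_n}
+\frac{1}{\ep T_n}\sum_\pm\|\nabla_\xi a_\pm\|_{L^2(|\xi|\leq2N)}\Big).
\]
Let $n\to\infty$ and then $\ep\to0$. Thus $\sup_{t\geq T_n}\|P_{\leq N}z_n(t)\|_\infty\to0$ for
each $N$. We conclude by using
$\|z_n\|_{10/3}\les\|P_{\leq N}z_n\|_\infty^{2/5}+N^{-2/5}$.
\end{proof}

\subsection{Proof of Proposition \ref{mainprop}}
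Let $T=T_n$ be given by Lemma \ref{lmor}. Let $(w_n,z_n)$ be the free solution with data
$\chi(x/T)\phi[T]$ at time $T$. By Lemma \ref{lrough}, the remaining data
$(1-\chi(x/T))\phi[T]$ tend to zero in $\cH$. Their contribution to \eqref{small} tends to zero
by the Sobolev inequality and \eqref{plane}. It therefore suffices to prove \eqref{small} for
$(w_n,z_n)$.

At time $T$ we have $\pa_tu+y\cdot\nabla u=(1-|y|^2)\pa_tu+y\cdot Yu$. Hence
\begin{align*}
T^{-1}Lw_n&=\chi Yu+T^{-1}(\nabla\chi)u,\\
T^{-1}(Sw_n+2w_n)&=\chi\left((1-|y|^2)\pa_tu+y\cdot Yu\right)+T^{-1}(y\cdot\nabla\chi+2\chi)u.
\end{align*}
Both expressions tend to zero in $L^2$ by Lemmas \ref{lrough} and \ref{lmor}. Since
$\cF(v)\les1$, Lemma \ref{lwave} shows that $\||w_n||v|\|_{L^2[[T_n,\infty)]}\to0$.

For $z_n$ we verify the assumption of Lemma \ref{lKG}. Let $B(t)=\chi(y)Yv$, so that
$\|B(t)\|_2^2\leq\Theta(t)$. Using the equations for $z_n$ and $v$, we find at time $T$
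\begin{equation}\label{Lz}
T^{-1}Lz_n=B+O_{L^2}(T^{-1}),\qquad
T^{-1}\pa_tLz_n=\pa_tB+\chi y\,\pa_vW+O_{L^2}(T^{-1}).
\end{equation}
The first expression tends to zero in $L^2$. By \eqref{struct},
\[
\|\chi y\,\pa_vW\|_{H^{-2}}\les\|\chi\nabla W\|_{3/2}\les\Theta(T)^{\frac12}\|\phi\|_6\to0.
\]

It remains to treat $\pa_tB$. The equation for $v$ shows that $\pa_t^2v$ is bounded in
$H^{-1}$. It also shows that $\pa_t^3v$ is bounded in $H^{-2}$, because $|\phi|^2|\pa_t\phi|$
is bounded in $L^{6/5}$. Thus $\pa_t^2B$ is bounded in $H^{-2}$ for $t\geq1$. Fix $0<\ep<1$. By
Lemma \ref{lmor} there are $s_n\in[\ep/2,\ep]$ with $\|B(T_n+s_n)\|_2\to0$. By Taylor's formula,
\[
\|\pa_tB(T_n)\|_{H^{-2}}\les\ep^{-1}\left(\|B(T_n)\|_2+\|B(T_n+s_n)\|_2\right)+\ep.
\]
As $\ep$ is arbitrary, $\pa_tB(T_n)\to0$ in $H^{-2}$. So both expressions in \eqref{Lz} tend to
zero in $H^{-2}$, and Lemma \ref{lKG} completes the proof.\qed

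\section{Decay of the Solution}
In this section we assume that
\begin{equation}\label{hyp}
\lim_{t\to\infty}\eta(t)=0,\qquad\beta([0,\infty))<\infty,\qquad\gamma([0,\infty))<\infty.
\end{equation}
These assumptions are proved in Section 5, which does not use the present section. Here the
implicit constants may depend on the solution, but not on the endpoints $T$ and $T'$.

\begin{prop}\label{pweak}
Assume \eqref{hyp}. Then $\eta\in L^5(0,\infty)$ and part (3) of Theorem \ref{thm1} holds.
\end{prop}
\begin{proof}
Let $I=[T,T']$, $T\geq0$. We estimate the three parts of $v$ in \eqref{duhamel}. For $v^T$ we
use \eqref{str10}. For $v^{(1)}$ we combine \eqref{factor}, \eqref{dual1} and \eqref{str10},
and apply the Christ-Kiselev lemma with $2<\frac52$. For $v^{(2)}$ we use \eqref{disp},
Young's inequality and $\|\cN_2\|_{10/9}\les\eta^3$. The result is
\[
\|P_Nv\|_{L^{5/2}L^{10}[I]}\les N^{\frac45}\left(1+\|\eta\|_{L^{15/2}(I)}^3\right).
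\]
By the first inequality in \eqref{interp},
\[
\|\eta\|_{L^5(I)}\les\sum_NN^{-\frac1{10}}\left(1+\|\eta\|_{L^{15/2}(I)}^{\frac32}\right)
\les1+\|\eta\|_{L^\infty(I)}^{\frac12}\|\eta\|_{L^5(I)}.
\]
For large $T$ the last term can be absorbed. Letting $T'\to\infty$ gives $\eta\in L^5$.

Consider the profiles
\[
U=e^{-it|D|}(u-i|D|^{-1}\pa_tu),\qquad V=e^{-it\La}(v-i\La^{-1}\pa_tv).
\]
They are bounded in $\dot H^1$ and $H^1$ respectively, and satisfy
\[
\pa_tU=ie^{-it|D|}|D|^{-1}\cN_0,\qquad\pa_tV=ie^{-it\La}\La^{-1}(\cN_1+\cN_2).
\]
By \eqref{dual0}, \eqref{dual1} and the dual of \eqref{str10},
\begin{equation}\label{cauchy}
\|U(T')-U(T)\|_2+\|V(T')-V(T)\|_2\les\beta(I)+\sum_NN^{-\frac15}\|\eta\|_{L^5(I)}^3.
\end{equation}
The right side tends to zero as $T\to\infty$, uniformly in $T'$. Hence there are
$U_+\in\dot H^1$ and $V_+\in H^1$ such that $U-U_+$ and $V-V_+$ tend to zero in $L^2$. These
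differences are bounded in $\dot H^1$, so they tend to zero in $H^s$ for all $s<1$. Take
$\phi_+=\operatorname{Re}(e^{it|D|}U_+,e^{it\La}V_+)$.
\end{proof}

\begin{prop}\label{pL4}
Assume \eqref{hyp} and $\phi[0]\in\cX$. Then $\phi[t]\in\cX$ for $t\geq0$, and $\phi$ and
$|D|^{\frac12}\phi$ belong to $L^4[[0,\infty)]$.
\end{prop}
\begin{proof}
We first estimate $u$ on $[0,\infty)$. The free wave $u^0$ is in $L^4$ by \eqref{str4}. Let
$d=u-u^0$. By \eqref{cauchy} and the energy bound, $d[t]$ is bounded both in
$L^2\times\dot H^{-1}$ and in $\dot H^1\times L^2$. Hence $\phi[t]\in\cX$ and
\[
\|\dot P_Nd\|_{L^\infty L^2}\les\min\{1,N^{-1}\}.
\]
From \eqref{factor}, \eqref{dual0}, \eqref{dualN}, \eqref{str10} and the Christ-Kiselev lemma,
\[
\|\dot P_Nd\|_{L^{5/2}L^{10}}\les N^{\frac45}\min\{1,N^{-\frac12}\}.
\]
Interpolate these two bounds with weights $\frac38$ and $\frac58$. We get
$\|\dot P_Nd\|_{L^4}\les\min\{N^{1/2},N^{-3/16}\}$, which is summable in $N$. Thus
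$u\in L^4[[0,\infty)]$.

For $I=[T,T']$ let
\[
X(I)=\||D|^{\frac12}u\|_{L^4[I]}+\|\jD^{\frac12}v\|_{L^4\cap L^{10/3}[I]}.
\]
This is finite by Duhamel's formula and the homogeneous case of \eqref{str4}, since
$\nabla W\in L^\infty L^2$. It is continuous in $T'$ and vanishes at $T'=T$. The fractional
Leibniz rule \cite{CW} states, in the form we need, that
\begin{equation}\label{leibniz}
\||D|^{\frac12}(f_1f_2f_3)\|_{4/3}\les\sum_i\||D|^{\frac12}f_i\|_4\prod_{j\neq i}\|f_j\|_4.
\end{equation}
We apply \eqref{str4} to $|D|^{1/2}u$ and $\jD^{1/2}v$, and use $|\pa_vW|\les|\phi|^2|v|$. This
gives
\[
X(I)\les1+\left(\|u\|_{L^4[I]}^2+\|v\|_{L^4[I]}^2\right)X(I).
\]
By H\"older's inequality and the embedding $W^{\frac12,\frac{10}3}\subset L^{\frac{25}6}$,
\[
\|v\|_{L^4[I]}\leq\|v\|_{L^\infty L^{10/3}[I]}^{\frac16}\|v\|_{L^{10/3}L^{25/6}[I]}^{\frac56}
\les\|\eta\|_{L^\infty(I)}^{\frac16}X(I)^{\frac56}.
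\]
Therefore $X(I)\les1+\ep_T\big(X(I)+X(I)^{8/3}\big)$, where $\ep_T\to0$ as $T\to\infty$. For
large $T$, continuity in $T'$ yields $X([T,\infty))\les1$.
\end{proof}

\begin{prop}\label{ppoint}
Assume \eqref{hyp} and $\phi_0,\phi_1\in C_0^\infty$. Then the estimates of Theorem \ref{thm3}
hold for $t\geq0$.
\end{prop}
\begin{proof}
Translate time so that the data are given at $t_0\geq2$ and $\phi$ is supported in
$|x|\leq t-1$ for $t\geq t_0$. Let $Z$ denote the translations, rotations and boosts. They
commute with both linear operators. We claim that $Z^\alpha\phi\in L^4[[t_0,\infty)]$ for all
$\alpha$. For $\alpha=0$ this is Proposition \ref{pL4}. If it holds for all lower orders, then
\eqref{str4} gives
\[
\|Z^\alpha\phi\|_{L^4[[T,T']]}\leq C_{\alpha,T}
+C\|\phi\|_{L^4[[T,\infty)]}^2\|Z^\alpha\phi\|_{L^4[[T,T']]}.
\]
Choosing $T$ large proves the claim. In particular $Z^\alpha(\nabla W)\in L^{4/3}$.

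Let $H_s$ be the hyperboloid $t^2-|x|^2=s^2$, $t>0$, with $s\geq t_0$. The energy inequality
for $Z^\alpha v$ between $\{t=t_0\}$ and $H_s$ gives
\[
\int_{H_s}|Z^\alpha v|^2dx\les
C_\alpha+\|Z^\alpha\pa_vW\|_{L^{4/3}}\|\pa_tZ^\alpha v\|_{L^4},
\]
and the right side is independent of $s$. Klainerman's Sobolev inequality on hyperboloids
(\cite{klainerman}, \cite[Lemma 7.6.1]{hormander}) states that
\[
\sup_{H_s}t^3|f|^2\les\sum_{|\alpha|\leq2}\int_{H_s}|Z^\alpha f|^2dx.
\]
The part of the support with $t^2-|x|^2\leq t_0^2$ is compact. Hence
$|\pa^\alpha v|\leq C_\alpha t^{-3/2}$ for all $\alpha$.

Now fix $j$ and let $\mu$ be the supremum of $\sum_{|\alpha|\leq j}t|\pa^\alpha u|$ over
$[T,T']\times\R^3$. At times $s\in[T,T']$, the function $\pa^\alpha\cN_0$ is supported in the
ball $|x|\leq s$ and bounded by $C_j\mu s^{-4}$. A sphere of radius $t-s$ meets this ball in a
set of area $O(\min\{s,t-s\}^2)$. Thus for $t\in[T,T']$
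\[
|G(1_{[T,\infty)}\pa^\alpha\cN_0)|\leq C_j\mu\int_T^t\frac{\min\{s,t-s\}^2}{s^4(t-s)}\,ds
\leq\frac{C_j\mu}{tT}.
\]
The free wave with data $\pa^\alpha u[T]\in C_0^\infty$ is bounded by $C_{j,T}\,t^{-1}$. Hence
$\mu\leq C_{j,T}+C_jT^{-1}\mu$, with $C_j$ independent of $T$. For large $T$ this bounds $\mu$
uniformly in $T'$.
\end{proof}

\section{Bootstrap Argument}
We now prove the assumptions of the previous section. The implicit constants again depend only
on $M$, $W$ and $E$.

\begin{prop}\label{pboot}
Every finite energy solution satisfies \eqref{hyp}.
\end{prop}

Let $T=T_n$ be given by Proposition \ref{mainprop}. Choose positive numbers $\delta=\delta_n\to0$
that bound the left side of \eqref{small}, and take $n$ large enough that $\delta<1$. For
$I=[T,T']$ put $\eta_I=\sup_I\eta$. Our bootstrap assumption is
\begin{equation}\label{BA}
\eta_I\leq\eta_0,
\end{equation}
where the small constant $\eta_0$ depends only on $M$, $W$ and $E$.

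\subsection{Estimates for the Wave Component}
By \eqref{duhamel} and \eqref{struct}, on $I$ we have
\[
|u|\leq|u^T|+C\,G\big(1_I|v|\cdot|u||v|\big).
\]
Multiply by $|v|$, and apply \eqref{kato} and Lemma \ref{lflux}:
\[
\beta(I)\leq\delta+C\cK_I(v)^2\beta(I)\leq\delta+C\eta_0^{\frac58}\beta(I).
\]
We know that $\beta(I)$ is finite. If $\eta_0$ is small, it follows that
\begin{equation}\label{beta}
\beta(I)\leq2\delta.
\end{equation}
Next multiply by $|z|$, where $z$ is a free Klein-Gordon solution with $\|z\|_\cE\leq1$. By
\eqref{plane}, \eqref{kato} and Lemma \ref{lflux},
\begin{equation}\label{gamma}
\gamma(I)\les\sup_z\big(\cF(z)\|u^T\|_\cE+\cK_I(z)\,\cK_I(v)\,\beta(I)\big)\les1.
\end{equation}

\subsection{Estimates for the Klein-Gordon Component}
Let $t\in I$. We have $\|v^T(t)\|_{10/3}\leq\delta$. From \eqref{factor}, \eqref{dual1},
\eqref{beta} and \eqref{gamma},
\[
\|v^{(1)}(t)\|_2\les\gamma(I)\beta(I)\les\delta.
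\]
By \eqref{disp}, $\|P_Nv^{(2)}(t)\|_{10}\les N^{4/5}\eta_I^3$. We use Bernstein's inequality for
$v^T$ and $v^{(1)}$ to get
\[
\|P_Nv(t)\|_{10}\les N^{\frac65}\delta+N^{\frac45}\eta_I^3.
\]
The first inequality in \eqref{interp} then gives
\[
\|P_Nv(t)\|_{10/3}\les N^{\frac1{10}}\delta^{\frac12}+N^{-\frac1{10}}\eta_I^{\frac32}.
\]
Sum this over $N\leq\delta^{-1}$, and use the second inequality in \eqref{interp} for
$N>\delta^{-1}$. We obtain
\begin{equation}\label{close}
\eta_I\leq C_1\left(\delta^{\frac25}+\eta_I^{\frac32}\right),
\end{equation}
where $C_1$ is independent of $n$, $T'$ and $\eta_0$.

\subsection{Proof of Proposition \ref{pboot}}
Decrease $\eta_0$ so that $C_1\eta_0^{1/2}\leq\frac12$. By \eqref{close}, assumption \eqref{BA}
implies $\eta_I\leq2C_1\delta^{2/5}$. For large $n$ this is less than $\frac12\eta_0$, and also
$\eta(T)\leq\delta<\eta_0$. Since $\eta$ is continuous, \eqref{BA} holds for all $T'\geq T$.
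Consequently, for all large $n$,
\[
\sup_{t\geq T_n}\eta(t)\leq2C_1\delta_n^{\frac25},\qquad
\beta([T_n,\infty))\leq2\delta_n,\qquad\gamma([T_n,\infty))\les1.
\]
Letting $n\to\infty$ in the first bound gives $\eta(t)\to0$. Since $\beta$ and $\gamma$ are
finite on bounded intervals, \eqref{hyp} follows.\qed

\section{Proof of the Main Theorems}
By Proposition \ref{pboot}, all results of Section 4 apply. By time reversal they also hold for
negative times. Part (1) of Theorem \ref{thm1} follows from $\eta(t)\to0$ and the boundedness
of $v$ in $L^2\cap L^6$. Parts (2) and (3) follow from \eqref{hyp} and Proposition \ref{pweak}.
Theorem \ref{thm3} is Proposition \ref{ppoint}.

\bigskip

For Theorem \ref{thm2}, put $\|\phi\|_{\mathcal S(I)}=\|\phi\|_{L^4[I]}+\||D|^{1/2}\phi\|_{L^4[I]}$.
If $\phi[0]\in\cX$, then $\|\phi\|_{\mathcal S(\R)}<\infty$ by Proposition \ref{pL4}. By
\eqref{leibniz} and H\"older's inequality,
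\begin{equation}\label{tri}
\|\jD^{\frac12}(\nabla W(\phi)-\nabla W(\tilde\phi))\|_{L^{4/3}[I]}
\les\left(\|\phi\|_{\mathcal S(I)}+\|\tilde\phi\|_{\mathcal S(I)}\right)^2
\|\phi-\tilde\phi\|_{\mathcal S(I)}.
\end{equation}
Take $\tilde\phi=0$. Then \eqref{str4}, applied with zero and with one half derivative, shows
that the Duhamel integral converges in $\cX$ as $t\to\infty$. Thus $\phi_+[0]\in\cX$ and
$\|\phi[t]-\phi_+[t]\|_\cX\to0$. Moreover
\begin{equation}\label{final}
\phi(t)=\phi_+(t)+\int_t^\infty\frac{\sin((t-s)\Omega)}{\Omega}\nabla W(\phi(s))\,ds,\qquad
\Omega=\operatorname{diag}(|D|,\La).
\end{equation}

Conversely, let $\phi_+$ be any free solution with data in $\cX$. Its norm in
$\mathcal S([T,\infty))$ is small for large $T$. By \eqref{str4} and \eqref{tri}, the right
side of \eqref{final} is then a contraction on a small ball of $\mathcal S([T,\infty))$. The
fixed point is continuous with values in $\cX$ and approaches $\phi_+$ in $\cX$. It extends to
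a global finite energy solution, whose data at $t=0$ lie in $\cX$ by Proposition \ref{pL4} and
time reversal. This proves surjectivity. Two solutions with data in $\cX$ and the same $\phi_+$
both satisfy \eqref{final} and lie in this ball when $T$ is large, so they coincide. Theorem
\ref{thm2} is proved.

\bigskip

To prove Corollary \ref{corMKG}, solve \eqref{EQ} with $k=3$, $l=1$, $M=1$,
$W=\frac12|u|^2v^2$ and data $u[0]=\vec A[0]$, $v[0]=\psi[0]$. For every orthogonal map $O$
that fixes the $x_3$-axis pointwise, the system is invariant under
\[
(u,v)(t,x)\mapsto\big((\det O)\,O^{-1}u(t,Ox),\ v(t,Ox)\big).
\]
The fixed points of all these maps are exactly the pairs with $u$ azimuthal and $v$
axisymmetric. By uniqueness, the solution has this form for all time. Hence $\dv u=0$ and
$u\cdot\nabla v=0$. With $A_0=0$, $\vec A=u$ and $\psi=v$, we then have
\[
\pa^\nu F_{\mu\nu}=(\pa_t^2-\Delta)A_\mu,\qquad
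\operatorname{Im}(\psi\,\overline{D_\mu\psi})=-\psi^2A_\mu,\qquad
D^\mu D_\mu\psi=(-\pa_t^2+\Delta-|\vec A|^2)\psi.
\]
So $(A,\psi)$ solves \eqref{MKG}, and the corollary follows from Theorems \ref{thm2} and
\ref{thm3}.

\end{document}
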